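\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\N{\mathbb{N}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\pp{\mathcal{P}}
\def\cc{\mathcal{C}}
\def\aa{\mathcal{A}}
\def\kk{\mathcal{K}}
\def\ve{\varepsilon}
\def\dd{\mathrm{d}}
\def\dg{\mathrm{d}_{\mathrm{gr}}}
\def\vol{\mathrm{vol}}
\def\br{\bar r}
\def\la{\longrightarrow}
\def\rem{\noindent{\bf Remark. }}

\title{Explicit critical values for continuum percolation\\ on the Brownian plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We remove a Poisson collection of metric balls from the Brownian plane. For any bounded distribution of radii, we compute the probability that the root lies in an unbounded component of the remaining set. For scale invariant radii, which give the analog of Mandelbrot's fractal percolation, we prove that the remaining set is totally disconnected if and only if the intensity exceeds $49/512$.
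\end{abstract}

\section{Introduction}

The goal of this article is to solve exactly a model of continuum percolation in Brownian geometry. One throws metric balls at random on a surface and asks whether the uncovered region, called the vacant set, has large connected components. In the Euclidean plane this is the Boolean model \cite{MR}, whose critical intensity is known only numerically \cite{MM}. We show that, in the Brownian plane, the critical intensity and the percolation probability can be read off from the differential equation that governs the occupation measure of Brownian motion indexed by the Brownian tree.

Let us describe the setting. The Brownian sphere is the scaling limit of large random planar quadrangulations \cite{Uniq,Mie}. It is built from Brownian motion indexed by the Brownian tree, whose values encode the distances from one distinguished point. The Brownian plane $\pp$ is its infinite-volume version \cite{Plane}. It comes with a distance $D$, a volume measure $\vol$ and a root $\rho$. Le Gall and Riera \cite{LGR} found explicit laws for the local time of the tree-indexed Brownian motion and for the time it spends on either side of $0$, and interpreted them in terms of the area of a sphere and the volume of a ball. Like other explicit formulas of the theory \cite{BDG1,BG,Hull}, these results involve the distances from one point or from a few points. Percolation involves infinitely many centers, and a connectivity property of the complement of the balls. Nonetheless, the function
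\begin{equation}\label{defH}
H_\ve(w)=\big(2w-\sqrt{2\ve}\big)\sqrt{w+\sqrt{2\ve}},
\end{equation}
on which the formulas of \cite{LGR} are based, will be our starting point.

We now state our results. Let $\Lambda$ be a nonzero finite measure on $(0,\infty)$ with bounded support. Let $\br$ be the supremum of this support, and set $f(x)=\Lambda((x,\infty))$. Given $\pp$, consider a Poisson point measure $\sum_i\delta_{(x_i,r_i)}$ with intensity $\vol\otimes\Lambda$, and remove the closed balls of radius $r_i$ centered at $x_i$. Write $\cc$ for the component of $\rho$ in the vacant set ($\cc=\varnothing$ if $\rho$ is covered) and $|\cc|$ for its volume. Solve, backwards from $x=\br$, the system
\begin{equation}\label{system}
u''=4u^2-2f,\qquad J''=8\,u\,J,\qquad u(\br)=u'(\br)=J'(\br)=0,\quad J(\br)=1.
\end{equation}
We prove (Theorem \ref{main}) that
\begin{equation}\label{formula}
\P(\cc\hbox{ is unbounded})=\left\{\begin{array}{ll}\sqrt{J(0)}\quad&\hbox{if $J$ does not vanish on $[0,\br]$},\\ 0&\hbox{otherwise.}\end{array}\right.
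\end{equation}
At the critical point, $\P(|\cc|>x)$ decays like $x^{-1/7}$, and beyond it the decay is exponential. For balls of fixed radius $r$ and intensity $\lambda$, the second equation in \eqref{system} is a Lam\'e equation, and the critical value $\lambda r^4\approx 2.11$ is determined by the first zero of its solution (Corollary \ref{fixed}).

Since \eqref{formula} holds for every law of radii, it also gives access to fractal percolation. Take $\Lambda(\dd r)=4\lambda\,r^{-5}\mathbf{1}_{(0,1)}(r)\,\dd r$, which has infinite mass and is scale invariant apart from the cutoff at $1$, and remove open balls. We prove (Theorem \ref{fractal}) that the vacant set is totally disconnected if and only if
$$\lambda>\frac{49}{512}.$$
For $\lambda\leq 49/512$ we also compute the exponent of the percolation probability as the small balls are put in.

Let us compare these statements with earlier work. Bernoulli percolation on random triangulations has been solved by Angel \cite{Ang} and by Bernardi, Curien and Miermont \cite{BCM}. The exponent $1/7$ was found in that setting in \cite{GMS}, and M\'enard \cite{Men} computed the percolation probability. In those models the states of the vertices are independent, whereas here they are correlated through the metric, and the model is defined directly on the continuous space. For Euclidean fractal percolation, a phase transition with connectivity at the critical point was established in \cite{CCD,BC}, but the critical value is unknown for squares and for disks. It is known for the Brownian loop soup, by the work of Sheffield and Werner \cite{SW}, which relies on conformal invariance. Theorem \ref{fractal} can be seen as a metric counterpart of their result. To our knowledge, no critical value for the Boolean model on a Brownian surface had been obtained before. We only deal with the vacant set: we expect that the union of the balls starts to percolate at the same threshold, but we do not prove it.

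Our method is to compute in two ways the weight of quadrangulations whose boundary is not covered. On the one hand, the vacant cluster of the boundary is a Boltzmann planar map. This is a gasket decomposition in the sense of \cite{LGM,BBG}, and the idea of studying a percolation cluster through its disk partition function is taken from \cite{BCM}. On the other hand, the boundary is uncovered exactly when no center falls too close to it. This condition only involves the distances from the boundary, and these are described by labeled trees as in \cite{CS,BDG1}. The weights of the Boltzmann map never have to be computed.

The paper is organized as follows. Section \ref{preli} collects facts about the Brownian plane and about the differential equation. Section \ref{secsphere} proves the key Proposition \ref{key}, which characterizes the law of the vacant cluster in the free Brownian sphere. Section \ref{secplane} passes to infinite volume and proves \eqref{formula}. Section \ref{secfractal} is devoted to fractal percolation.

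\section{Preliminaries}\label{preli}

\subsection{The Brownian sphere and the Brownian plane}

Under the Brownian snake excursion measure $\N_0$, we consider the free Brownian sphere $(\mathbf{m},D,\vol,\rho)$, normalized as in \cite{Disks,LGR}. It is a compact geodesic space, and $\rho$ is distributed according to the normalized volume measure. The total volume $\sigma$ has density $(2\sqrt{2\pi})^{-1}s^{-3/2}$, so that $\N_0(1-e^{-\ve\sigma})=\sqrt{\ve/2}$. We write $\N_0^{(s)}=\N_0(\cdot\mid\sigma=s)$. The Brownian plane $\pp$ is a geodesic space whose closed balls are compact. Its law is invariant when distances are multiplied by $L$ and volumes by $L^4$. We let $B(x,L)$ be the closed ball of radius $L$ centered at $x$, and $B_L=B(\rho,L)$. We will use the following three results.

\smallskip
\noindent{\bf (A)} Set $a=(9/8)^{1/4}$, and let $Q_n$ be a uniform rooted planar quadrangulation with $n$ faces. If $\delta\to0$ and $n\delta^4\to s>0$, the vertex set of $Q_n$, equipped with the distance $a\delta\,\dg$, with $\delta^4$ times the counting measure and with the root vertex, converges in distribution to the Brownian sphere under $\N_0^{(s)}$, in the pointed Gromov--Hausdorff--Prokhorov sense. See \cite{Uniq,Mie} and \cite[Theorem 7]{Disks}.

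\smallskip
\noindent{\bf (B)} For every $L>0$, one can couple $\pp$ with the sphere under $\N_0^{(s)}$ so that their balls $B_L$ are isometric with probability tending to $1$ as $s\to\infty$ \cite[Theorem 1]{Plane}. The isometry preserves the root and the volume (the latter is in fact a Hausdorff measure \cite{Haus}).

\smallskip
\noindent{\bf (C)} The hull $B^\bullet_r$ is the union of $B_r$ and of the bounded components of its complement in $\pp$. Its boundary size $Z_r$ is a process without positive jumps, which goes from $0$ to $\infty$ \cite{Hull}. If $T$ is a positive finite stopping time for the filtration of the hulls, then, given the hulls up to time $T$, the closure of the complement of $B^\bullet_T$ with its intrinsic metric is an infinite Brownian disk of perimeter $Z_T$. This is Riera's strong spatial Markov property \cite{Rie}. We apply it to $T_k=\inf\{r:Z_r\geq 4^k\}$, for which $Z_{T_k}=4^k$. Let $\aa_k$ be the interior of $B^\bullet_{T_{k+1}}\backslash B^\bullet_{T_k}$, equipped with its intrinsic metric, its volume measure and its inner and outer boundaries. Then the annuli $\aa_k$, $k\geq0$, with distances divided by $2^k$ and volumes by $2^{4k}$, are independent and identically distributed.

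\smallskip
The Boolean model with radius measure $\Lambda$ is defined on the sphere in the same way as on $\pp$, and we keep the notation $\P$ and $\N_0$ for the joint law of the space and the balls. The vacant set is open, so its components are path connected. We write $\cc(y)$ for the component of $y$.

\begin{lemma}\label{geom}
{\rm (i)} Let $c,\kappa>0$. With probability tending to $1$ as $L\to\infty$, the open $\kappa$-neighborhood of every connected subset of $B_L\subset\pp$ with diameter at least $cL$ has volume greater than $\sqrt L$.

\noindent{\rm (ii)} For every $L,x,K>0$, we have in the Brownian plane
$$\E\Big[\vol\{y\in B_L: |\cc(y)|>x,\ \vol(B(y,L))\leq K\}\Big]\leq K\,\P(|\cc|>x).$$
\end{lemma}

\begin{proof}
(i) Under $\N^{(s)}_0$, the volume is the image of Lebesgue measure under a map from $[0,s]$ onto $\mathbf m$ which is H\"older continuous with any exponent less than $1/4$. So all balls of small enough radius $t$ have volume at least $t^{17/4}$. By (B) and scaling, with probability tending to $1$, all balls of radius $\kappa/2$ centered in $B_L\subset\pp$ have volume at least $(\kappa/2)^{17/4}L^{-1/4}$. A connected set as in the statement contains the centers of at least $cL/(4\kappa)$ disjoint such balls.

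(ii) On the sphere, $\int F(\rho,y)\,\vol(\dd y)$ and $\int F(y,\rho)\,\vol(\dd y)$ have the same mean, because $\rho$ is uniform. By (B), this mass transport identity extends to $\pp$ when $F\geq0$ is bounded, depends on a bounded neighborhood of the two points $z,y$, and vanishes unless $D(z,y)\leq L$ and both $B(z,L)$ and $B(y,L)$ have volume less than a fixed constant. The indicator of $\{D(z,y)\leq L,\ |\cc(y)|>x,\ \vol(B(y,L))\leq K\}$ is an increasing limit of such functions, and the bound follows.
\end{proof}

\subsection{The differential equation}

Solutions of our equations are $C^1$ functions with an absolutely continuous derivative. We repeatedly use the following form of Sturm's comparison argument.

\smallskip
\noindent{\bf (S)} Suppose that $\phi>0$, $\phi''=q\phi$ and $g''\geq qg$ on $(x_0,\br]$. Then $g'\phi-g\phi'$ is nondecreasing. If this function is nonpositive at $\br$, then $g/\phi$ is nonincreasing on $(x_0,\br]$.

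\smallskip
Applying (S) with $\phi=J$ and $g=-u$ shows that the solution of \eqref{system} satisfies $u\leq0$ as long as $J>0$. Since $u''\geq-2f(0)$, we also have $u\geq -f(0)\br^2$. Hence the solution does not explode before $J$ vanishes, and exactly one of the following cases occurs. We call $\Lambda$
\begin{itemize}
\item {\it supercritical} if $J>0$ on $[0,\br]$;
\item {\it critical} if $J>0$ on $(0,\br]$ and $J(0)=0$;
\item {\it subcritical} if $J$ vanishes at some point of $(0,\br)$.
\end{itemize}
These words refer to the vacant set. We let $\theta(\Lambda)$ be the right-hand side of \eqref{formula}.

For $\ve\geq0$ and $v>0$, the problem
\begin{equation}\label{halfline}
u''=4u^2-2(\ve+f)\ \hbox{ on }[0,\infty),\qquad u(0)=v,
\end{equation}
has a unique bounded nonnegative solution. Indeed, $0$ is a subsolution and $v\vee\sqrt{(\ve+f(0))/2}$ is a supersolution. Moreover, the absolute difference of two such solutions is convex, bounded and zero at the origin. We set
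$$N_\ve(v)=-u'(0).$$
On $[\br,\infty)$, the function $|u-\sqrt{\ve/2}|$ is convex and bounded, and $u$ converges monotonically to $\sqrt{\ve/2}$. Integrating the equation once, we get
\begin{equation}\label{robin}
u'(\br)=-\sqrt{2/3}\;H_\ve(u(\br)),
\end{equation}
with $H_\ve$ as in \eqref{defH}. Conversely, a nonnegative solution on $[0,\br]$ that satisfies \eqref{robin} extends to a bounded nonnegative solution on $[0,\infty)$.

\section{The vacant cluster in the free Brownian sphere}\label{secsphere}

For $\ve,\mu\geq0$, set
$$M(\ve,\mu)=\N_0\Big(1-\frac{|\cc|}{\sigma}\,e^{-\ve\sigma-\mu|\cc|}\Big).$$
Given the sphere, there is no ball with probability $e^{-f(0)\sigma}$, and in that case $|\cc|=\sigma$. It follows that
\begin{equation}\label{boundM}
\sqrt{(f(0)+\mu)/2}-\sqrt{f(0)/2}\;\leq\; M(\ve,\mu)\;\leq\;\sqrt{(f(0)+\ve+\mu)/2}.
\end{equation}
The function $M$ is continuous, and it is strictly increasing in $\mu$.

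\begin{proposition}\label{key}
For every $\ve\geq0$ and $v>0$,
\begin{equation}\label{keyeq}
N_\ve''(v)=\frac34\sqrt{\frac32}\int_0^\infty\frac{\dd\mu}{(v+2M(\ve,\mu))^{5/2}}.
\end{equation}
\end{proposition}

The proof goes through a discrete model. We fix $\ve\geq0$ and a small $\delta>0$. All maps are planar, rooted and bipartite, and they are colored so that the root vertex is black. Each vertex of a quadrangulation carries an independent Poisson collection of {\it sources}, whose radii have intensity $\delta^4\Lambda$. A source of radius $r$ has {\it range} $\lceil r/(a\delta)\rceil\geq1$, and it {\it covers} the black vertices whose distance from the source is at most this range. White vertices are never covered.

The {\it cluster} is the component of the root after the covered vertices have been deleted. Unless it is empty, it is a map that contains the root edge. Let $X_n$ be the number of vertices of the cluster in $Q_n$. Set $\tau=e^{-\delta^4(\ve+f(0))}$ and $\pi_n=4^{-n}\frac1{n+1}\binom{2n}{n}$, so that $\sum_{n\geq1}\pi_n=1$. For $0<t\leq\tau$, define
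\begin{equation}\label{defR}
R(t)=t+\frac1t\sum_{n\geq1}\pi_n\,\E\Big[\frac{X_n}{n+2}\,\Big(\frac t\tau\Big)^{X_n}\,e^{-\ve\delta^4(n+2)}\Big].
\end{equation}
We also consider quadrangulations $Q$ with a boundary of length $2p$, not necessarily simple, which are rooted on the boundary. Let $n(Q)$ be the number of inner faces of $Q$, and set
$$A(z)=\tau+\sum_{p\geq1}z^p\sum_Q12^{-n(Q)}\,e^{-\ve\delta^4\#V(Q)}\;\P(\hbox{no boundary vertex of $Q$ is covered}).$$

\begin{lemma}\label{gasket}
For $0<t\leq\tau$, we have $R(t)\leq2$ and $2-R(t)\geq2\sqrt{1-t}-2\sqrt{1-\tau}$. For $0<z<1/8$,
$$A(z)=\int_0^\tau\frac{\dd t}{\sqrt{1-4zR(t)}}.$$
\end{lemma}

\begin{proof}
A {\it filling} of degree $2k$ is a quadrangulation with a simple boundary of length $2k$ and at least one inner face, together with sources on its inner vertices. We call it {\it admissible} if the following holds, distances being measured in the filling:
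\begin{enumerate}
\item[(1)] no inner edge is incident to a black boundary vertex;
\item[(2)] no boundary vertex is covered;
\item[(3)] every inner vertex adjacent to a white boundary vertex is covered.
\end{enumerate}
Let $C$ be a map with at least one edge. We claim that the configurations with cluster $C$ are exactly those obtained by putting no source on $C$ and gluing an admissible filling in each face of $C$.

Suppose first that the cluster is $C$. Every vertex of $C$ is within distance $1$ of a black vertex of $C$, so it carries no source. Properties (1) and (2) are clear. A vertex $b$ as in (3) is black and is not in $C$, so it is joined to a source by a path whose length is at most the range. If this path met $C$, it would do so before its last step, and the source would cover a black vertex of $C$. So the path stays in the filling, which gives (3).

Conversely, suppose that all fillings are admissible, and consider a path from a source to a black vertex of $C$. By (1), it first meets $C$ at a white vertex. Replacing the rest of the path by one boundary edge, we get a path that is not longer, stays in the filling and ends at a black boundary vertex. By (2), no vertex of $C$ is covered. By (1) and (3), $C$ is the whole cluster. This proves the claim. It holds in the same way for a quadrangulation with an uncovered boundary, in which case $C$ contains the boundary and the outer face is not filled.

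Let $q_k$ be the total weight of admissible fillings of degree $2k$, counted with $1/12$ per inner face, $e^{-\ve\delta^4}$ per inner vertex, and the Poisson law for the sources. By the claim, the configurations with cluster $C$ have total weight $\tau^{\#V(C)}q(C)$, where $q(C)$ is the product of the numbers $q_{\deg/2}$ over the filled faces. There are $2\cdot12^n\pi_n/(n+2)$ rooted quadrangulations with $n$ faces, and each has $n+2$ vertices. Therefore \eqref{defR} reads
$$R(t)=t+\frac12\sum_C\#V(C)\,t^{\#V(C)-1}\,q(C),$$
where the sum is over rooted bipartite maps with at least one edge. This is the generating function of mobiles in the bijection of Bouttier, Di Francesco and Guitter \cite{BDG2}. Let $W_p(t)$ be the sum of $t^{\#V(C)}q(C)$ over maps $C$ with a boundary of length $2p$. The same bijection gives the classical identity $W_p'(t)=\binom{2p}pR(t)^p$ between series with nonnegative coefficients (see also \cite{BBG}). Since $A(z)=\tau+\sum_{p\geq1}W_p(\tau)z^p$, the formula for $A(z)$ follows.

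Finally, $X_n>0$ requires that the root vertex carry no source, so $R(t)\leq R(\tau)\leq\tau+1\leq2$. The weights $q_k=\frac1{12}\mathbf{1}_{\{k=2\}}$ would give the series $2-2\sqrt{1-t}$. As $q_2\geq1/12$, the difference between $R(t)$ and this series is nondecreasing, which gives the lower bound on $2-R(t)$.
\end{proof}

We turn to the second evaluation of $A(z)$.

\begin{lemma}\label{trees}
Let $v>0$, $\xi=\delta^2v/\sqrt2$ and $z=(1-\xi)/8$. Then
$$\lim_{\delta\to0}\ \delta^{-3}\Big(A(z)-\frac43+\frac43\,\xi\Big)=a^{-1}N_\ve(v).$$
\end{lemma}

\begin{proof}
Given $Q$ with a boundary of length $2p$, add a vertex $v_*$ in the outer face, join it to the $p$ black corners of this face, and root the result at the edge from $v_*$ to the root corner. This is a bijection onto the rooted quadrangulations whose root vertex has degree $p$ and is not incident twice to the same face. Label the vertices by their distance from $v_*$. Schaeffer's bijection \cite{CS} then gives a plane tree on $V(Q)$ with positive labels and root label $1$, such that labels vary by at most $1$ along edges. The faces incident to $v_*$ correspond to the tree edges with labels $(1,2)$ or $(1,1)$, and the second type is the excluded one. So the tree has $p$ edges of type $(1,2)$, no edge of type $(1,1)$, and $n(Q)$ other edges.

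A vertex with label $j$ is at distance $j-1$ from the set of black boundary vertices. The sources at different vertices are independent, so the weight of $Q$ in $A(z)$ includes a factor
$$t_j=\exp\Big(-\delta^4\big(\ve+f((j-2)^+a\delta)\big)\Big)\geq\tau$$
for each vertex with label $j$, and these factors account for both $\ve$ and the sources. For $j\geq2$, let $T_j$ be the generating function of trees with the same rules and weights but with root label $j$. Set $T_1=12zA(z)$. Decomposing at the root gives
$$A(z)=\frac{t_1}{1-zT_2},\qquad T_j=\frac{t_j}{1-\frac1{12}(T_{j-1}+T_j+T_{j+1})},\quad j\geq2.$$
An induction on the height of the trees shows that $A(z)\leq4/3$ and $T_j\leq2$. In terms of $y_j=2-T_j\in[0,2)$, the equations become
\begin{align}
(2-y_j)(y_{j+1}-2y_j+y_{j-1})&=3y_j^2-12(1-t_j),\qquad j\geq2,\label{rec}\\
(2-y_1)(z^{-1}-2+y_2)&=12\,t_1.\label{bdry}
\end{align}

We have $y_j\leq y_1\vee2\sqrt{1-\tau}$ for all $j$. Otherwise, by \eqref{rec}, the sequence would be increasing and convex from the first index at which this fails, hence unbounded. Since $z^{-1}=8+8\xi+O(\delta^4)$, equation \eqref{bdry} gives $6y_1\leq2y_2+O(\delta^2)$. Therefore $y_j=O(\delta^2)$ uniformly in $j$. By \eqref{rec}, the second differences are uniformly $O(\delta^4)$, and so the first differences are uniformly $O(\delta^3)$. Coming back to \eqref{bdry}, we get
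$$y_1=4\xi+\tfrac12(y_2-y_1)+O(\delta^4),$$
and thus
\begin{equation}\label{Aexp}
A(z)=\frac{2-y_1}{12z}=\frac43-\frac43\,\xi-\frac13(y_2-y_1)+O(\delta^4).
\end{equation}
Define $u_\delta((j-1)a\delta)=y_j/(2\sqrt2\,\delta^2)$. The preceding bounds show that $u_\delta$ and its difference quotients converge locally uniformly along subsequences. Any limit $u$ is bounded and nonnegative, with $u(0)=v$. As $2\sqrt2\,a^2=3$, equation \eqref{rec} shows that $u$ solves \eqref{halfline}. By uniqueness, $\delta^{-3}(y_2-y_1)$ converges to $-2\sqrt2\,aN_\ve(v)=-3a^{-1}N_\ve(v)$, and we conclude with \eqref{Aexp}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For $y\in\mathbf m$, set $\psi(y)=\min_i(D(y,x_i)-r_i)$, and let $h(y)$ be the supremum, over all paths from $\rho$ to $y$, of the minimum of $\psi$ along the path. Then $\cc=\{h>0\}$. We first assume that
\begin{equation}\label{noatom}
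\vol\{h=0\}=0,\qquad\N_0\hbox{ a.e.}
\end{equation}

Let $s>0$ and $n=\lfloor s\delta^{-4}\rfloor$. By (A) and Skorokhod's theorem, we may embed the rescaled $Q_n$ and the sphere under $\N_0^{(s)}$ in a common space, so that the sets, the measures and the roots converge almost surely. We may also couple the Poisson processes so that the centers converge and the radii are eventually the same. Define $\psi_\delta$ and $h_\delta$ on $Q_n$ in the same way as $\psi$ and $h$, using the distance $a\delta\,\dg$. A path in either space can be followed in the other one with a uniform error $o(1)$. Hence $h_\delta(y_\delta)\to h(y)$ whenever $y_\delta\to y$. The discrete cluster contains $\{h_\delta\geq a\delta\}$ and is contained in $\{h_\delta\geq0\}$. By \eqref{noatom}, it follows that $\delta^4X_n\to|\cc|$, for a.e. $s$.

Take $t=\tau(1-\mu\delta^4)$ with $\mu\geq0$ fixed. By \eqref{defR},
$$2-R(t)=\sum_{n\geq1}\pi_n\,\E\Big[1-\frac{X_n}{n+2}(1-\mu\delta^4)^{X_n}e^{-\ve\delta^4(n+2)}\Big]+O(\delta^4).$$
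By considering the event that there is no source, we see that the expectation is $O(1\wedge n\delta^4)$. Since $\pi_n\sim\pi^{-1/2}n^{-3/2}$, dominated convergence gives
$$\delta^{-2}(2-R(t))\la2\sqrt2\,M(\ve,\mu).$$
With $z$ as in Lemma \ref{trees}, we obtain $\delta^{-2}(1-4zR(t))\to(v+2M(\ve,\mu))/\sqrt2$. Furthermore, Lemma \ref{gasket} bounds $\delta^{-2}(1-4zR(t))$ from below by $(v/\sqrt2)\vee(\sqrt\mu-C)$, for a constant $C$ and all $0\leq\mu<\delta^{-4}$. Differentiating the formula of Lemma \ref{gasket} twice, we get
$$\delta^{-3}\,\frac{\partial^2}{\partial v^2}A(z)=\frac{3\tau}{32}\int_0^{\delta^{-4}}\frac{R(t)^2\,\dd\mu}{\big(\delta^{-2}(1-4zR(t))\big)^{5/2}}\ \la\ \frac34\,2^{1/4}\int_0^\infty\frac{\dd\mu}{(v+2M(\ve,\mu))^{5/2}},$$
locally uniformly in $v>0$. Comparing with Lemma \ref{trees}, and noting that $2^{1/4}a=\sqrt{3/2}$, we get \eqref{keyeq}.

To remove assumption \eqref{noatom}, add $\kappa>0$ to all radii. The cluster becomes $\{h>\kappa\}$, so \eqref{noatom} holds for the new model for all but countably many $\kappa$. Let $\kappa\downarrow0$ along such values. The clusters increase to $\cc$. By dominated convergence and \eqref{boundM}, the right-hand side of \eqref{keyeq} converges locally uniformly in $v$. The functions $N_\ve$ converge pointwise, by compactness and by uniqueness for \eqref{halfline}. So \eqref{keyeq} holds in general.
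\end{proof}

\section{The percolation probability}\label{secplane}

The information about large clusters is contained in the first singularity of the analytic continuation of $N_0$ to negative values of $v$. We start by locating this singularity.

For $w\geq0$, solve backwards from $\br$ the equations
$$u_w''=4u_w^2-2f,\quad u_w(\br)=w,\quad u'_w(\br)=-\sqrt{8/3}\,w^{3/2},$$
$$K_w''=8u_wK_w,\quad K_w(\br)=1,\quad K'_w(\br)=-\sqrt{6w}.$$
These solutions depend analytically on $\sqrt w$, and $K_w=\partial_wu_w$. For $w=0$ we recover \eqref{system}, with $K_0=J$. Let $I$ be the set of all $w$ such that $u_w$ is defined on $[0,\br]$ and $K_w>0$ on $[0,\br]$. It is open in $[0,\infty)$.

By \eqref{robin}, the solution of \eqref{halfline} with $\ve=0$ and $v=1$ coincides on $[0,\br]$ with $u_{w_1}$, for some $w_1\geq0$. This solution is strictly positive on $[0,\br]$. Indeed, a zero would be a double zero, and since $f>0$ on $[0,\br)$ the solution would be negative just to its left. In particular $w_1>0$ and $w_1\in I$. Let $w_*$ be the smallest $w\geq0$ such that $(w,w_1]\subset I$.

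On $(w_*,w_1]$, the functions $u_w$ increase with $w$, and they are bounded below by $-f(0)\br^2$. So $u_{w_*}$ is defined on $[0,\br]$ and $K_{w_*}\geq0$. As $K_{w_*}$ has no double zero, it is positive on $(0,\br]$. We set
$$v_*=u_{w_*}(0),$$
and we let $v\mapsto w(v)$ be the inverse of $w\mapsto u_w(0)$. It is analytic on a neighborhood of $(v_*,1]$. For $v$ close to $1$ we have $N_0(v)=-u'_{w(v)}(0)$, and we use this formula to continue $N_0$ analytically to $(v_*,1]$.

\begin{lemma}\label{edge}
We have $v_*=-2M(0,0)$. Set $x=v-v_*$. As $x\downarrow0$, the following holds.
\begin{enumerate}
\item[\rm(i)] If $\Lambda$ is supercritical, $w(v)\sim x/J(0)$.
\item[\rm(ii)] If $\Lambda$ is critical, $w(v)\sim c\,x^{2/3}$ and $N_0''(v)\sim c'x^{-4/3}$, for some $c,c'>0$.
\item[\rm(iii)] If $\Lambda$ is subcritical, then $w_*>0$. Both $w(v)$ and $N_0(v)$ are analytic functions of $\sqrt x$ near $0$, and the coefficient of $\sqrt x$ in $N_0(v)$ is not zero.
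\end{enumerate}
\end{lemma}

\begin{proof}
If $w_*=0$, then $J>0$ on $(0,\br]$. Let us check the converse. Suppose that $w<w'$, that both solutions exist on $(x_0,\br]$, and that $K_w>0$ there. We apply (S) with $\phi=K_w$ and $g=u_{w'}-u_w$, using the convexity of $w^{3/2}$ for the condition at $\br$. This gives $u_{w'}\geq u_w$. A second application, with $g=K_{w'}$, gives $K_{w'}\geq K_w$. Now suppose that $J>0$ on $(0,\br]$, and let $0<w<w_1$. As long as $u_w$ exists, we have $K_w\geq J$ and $u_0\leq u_w\leq u_{w_1}$. So $u_w$ is defined on $[0,\br]$. Moreover $K_w'J-K_wJ'\leq-\sqrt{6w}$ on $[0,\br]$, which forces $K_w(0)>0$ even if $J(0)=0$. Hence $w_*=0$. We have shown that $w_*>0$ if and only if $\Lambda$ is subcritical.

Next, $\dot K=\partial_wK_w$ solves $\dot K''=8u_w\dot K+8K_w^2$, so that $(\dot K'K_w-\dot KK_w')'=8K_w^3$. Integrating over $[0,\br]$,
\begin{equation}\label{wronsk}
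\dot K(0)K'_w(0)-\dot K'(0)K_w(0)=\sqrt{\frac3{2w}}+8\int_0^{\br}K_w^3.
\end{equation}
Since $\dd v/\dd w=K_w(0)$ and $N_0'(v)=-K'_w(0)/K_w(0)$, we get, for $w=w(v)$,
\begin{equation}\label{Nsecond}
N_0''(v)=K_w(0)^{-3}\Big(\sqrt{\frac3{2w}}+8\int_0^{\br}K_w^3\Big).
\end{equation}

Assertion (i) is immediate from $\dd v/\dd w=K_w(0)$. In the critical case, let $\widetilde J$ solve the same linear equation as $J$, with $\widetilde J(\br)=0$ and $\widetilde J'(\br)=-1$. The Wronskian gives $\widetilde J(0)=1/J'(0)>0$. As $u_w=u_0+O(w)$, we have $K_w(0)=\sqrt{6w}\,\widetilde J(0)+O(w)$. So $x$ is equivalent to a positive constant times $w^{3/2}$, and (ii) follows from \eqref{Nsecond}. In the subcritical case, $w_*\notin I$, so that $K_{w_*}(0)=0$ and $K_{w_*}'(0)>0$. By \eqref{wronsk}, $\dot K(0)>0$ at $w_*$. Thus $w\mapsto u_w(0)$ has a nondegenerate critical point at $w_*$, while the derivative of $w\mapsto u'_w(0)$ does not vanish there. This gives (iii).

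In all three cases, \eqref{Nsecond} shows that $N_0''(v)\to\infty$ as $v\downarrow v_*$. On the other hand, the right-hand side of \eqref{keyeq} with $\ve=0$ is analytic on $(-2M(0,0),\infty)$. It is a Stieltjes transform of a positive measure, so by the Landau--Pringsheim theorem it is singular at $-2M(0,0)$, which corresponds to the end of the support. The two functions agree near $v=1$, and so $v_*=-2M(0,0)$.
\end{proof}

\rem The quantity $M(0,0)$ is the $\N_0$-measure of the event that two independent uniform points are not connected in the vacant set. Lemma \ref{edge} computes it. Unless $\Lambda$ is subcritical, it equals $-u(0)/2$, with $u$ as in \eqref{system}.

\medskip
We now let the volume tend to infinity. For $\ve>0$, let $\nu_\ve$ be the law of $|\cc|$ under the probability measure $2\sqrt{2\ve}\,\sigma e^{-\ve\sigma}\cdot\N_0$. Fix a limit point $\nu$ of $\nu_\ve$ as $\ve\to0$, in the space of probability measures on $[0,\infty]$. For $\mu>0$, set
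$$\Phi(\mu)=\int(1-e^{-\mu x})\,\nu(\dd x),$$
and define $\Phi_\ve$ similarly from $\nu_\ve$. We view $\Phi$ as the distribution function of a finite measure $\dd\Phi$ on $[0,\infty)$, which has an atom of mass $\nu(\{\infty\})$ at $0$.

\begin{proposition}\label{keyplane}
There is a polynomial $P$ such that, for every $v\in(v_*,1]$,
\begin{equation}\label{planeeq}
\int_{[0,\infty)}\frac{\dd\Phi(\mu)}{\sqrt{v+2M(0,\mu)}}=\frac1{\sqrt{w(v)}}+P(v).
\end{equation}
\end{proposition}

\begin{proof}
We compare the singular parts of the two sides of \eqref{keyeq} as $\ve\to0$, for $v$ close to $1$. For $w$ close to $w_1$, we have a convergent expansion in powers of $\sqrt\ve$,
$$\sqrt{2/3}\,H_\ve(w)=\sqrt{8/3}\,w^{3/2}-\sqrt{3/2}\,w^{-1/2}\,\ve+3^{-1/2}w^{-3/2}\,\ve^{3/2}+O(\ve^2).$$
Since $K_{w_1}(0)>0$, the implicit function theorem applies to \eqref{halfline} and \eqref{robin}. It produces solutions that are positive on $[0,\br]$ and are analytic in $(v,\sqrt\ve)$ near $(1,0)$. There is no term of order $\sqrt\ve$. Therefore, writing $w=w(v)$, the coefficient $g$ of $\ve^{3/2}$ in the solution satisfies the linear problem
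$$g''=8u_wg,\qquad g(0)=0,\qquad g'(\br)=-\sqrt{6w}\,g(\br)-3^{-1/2}w^{-3/2}.$$
The Wronskian $g'K_w-gK_w'$ is constant. So the coefficient of $\ve^{3/2}$ in $N_\ve(v)$ is
$$n(v)=-g'(0)=\frac{w^{-3/2}}{\sqrt3\,K_w(0)}=-\frac2{\sqrt3}\,\frac{\dd}{\dd v}\big(w(v)^{-1/2}\big),$$
and we have $\sqrt\ve\,\partial_\ve^2N_\ve''(v)\to\frac34n''(v)$.

On the other hand, for $\ve>0$,
$$\partial_\ve M=\N_0\big(|\cc|e^{-\ve\sigma-\mu|\cc|}\big),\qquad-\partial^2_\ve M=\N_0\big(\sigma|\cc|e^{-\ve\sigma-\mu|\cc|}\big)=\frac{\Phi_\ve'(\mu)}{2\sqrt{2\ve}}.$$
Using $xe^{-x}\leq1-e^{-x}$, we see that $\partial_\ve M\leq(8\ve)^{-1/2}\wedge(2\mu)^{-1/2}$. Thanks to \eqref{boundM}, we may differentiate \eqref{keyeq} twice in $\ve$, and we get
$$\partial_\ve^2N_\ve''(v)=\frac34\sqrt{\frac32}\,\bigg(\frac5{2\sqrt{2\ve}}\int\frac{\dd\Phi_\ve(\mu)}{(v+2M(\ve,\mu))^{7/2}}+35\int_0^\infty\frac{(\partial_\ve M)^2\,\dd\mu}{(v+2M(\ve,\mu))^{9/2}}\bigg).$$
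The last integral is $O(\log(1/\ve))$. Furthermore $0\leq M(\ve,\mu)-M(0,\mu)\leq\sqrt{\ve/2}$, and $\dd\Phi_\ve$ converges vaguely to $\dd\Phi$ on $[0,\infty)$ along the chosen sequence. Hence
$$n''(v)=\frac{5\sqrt3}4\int_{[0,\infty)}\frac{\dd\Phi(\mu)}{(v+2M(0,\mu))^{7/2}}.$$
This says that the left-hand side of \eqref{planeeq} and $w(v)^{-1/2}$ have the same third derivative near $v=1$. By Lemma \ref{edge}, both are analytic on $(v_*,1]$, which completes the proof.
\end{proof}

We need a simple inversion lemma.

\begin{lemma}\label{abel}
Let $m$ be a finite measure on $[0,1]$. Suppose that $\int(x+y)^{-1/2}m(\dd y)=F(\sqrt x)$ for small $x>0$, where $F$ is analytic near $0$. Then, for small $t\geq0$, $m([0,t])$ is given by a convergent power series in $t$, whose linear coefficient is $-F'(0)/2$.
\end{lemma}

\begin{proof}
The identity extends to small complex $x\notin(-\infty,0]$. Let $x$ tend to $-t$ from above and take imaginary parts. For a.e. small $t>0$, we get
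$$\int_{[0,t)}(t-y)^{-1/2}m(\dd y)=-\mathrm{Im}\,F(i\sqrt t)=\sqrt t\,G(t),$$
where $G$ is analytic near $0$ and $G(0)=-F'(0)$. By Abel's inversion formula,
$$m([0,t])=\frac1\pi\int_0^t\frac{\sqrt s\,G(s)}{\sqrt{t-s}}\,\dd s=\frac t\pi\int_0^1\sqrt{\frac s{1-s}}\;G(ts)\,\dd s.\qedhere$$
\end{proof}

\begin{theorem}\label{main}
Consider the Boolean model with radius measure $\Lambda$ on the Brownian plane.
\begin{enumerate}
\item[\rm(i)] If $\Lambda$ is supercritical, $\P(\cc\hbox{ is unbounded})=\sqrt{J(0)}$.
\item[\rm(ii)] If $\Lambda$ is critical, $\cc$ is a.s. bounded, and $x^{1/7}\,\P(|\cc|>x)$ has a positive finite limit as $x\to\infty$.
\item[\rm(iii)] If $\Lambda$ is subcritical, $\cc$ is a.s. bounded, and $\E[e^{c|\cc|}]<\infty$ for some $c>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Multiply \eqref{planeeq} by $\sqrt{v-v_*}$ and let $v\downarrow v_*$. By Lemma \ref{edge}, we get $\nu(\{\infty\})=\theta(\Lambda)$ in all three cases.

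We next relate $\nu$ to the Brownian plane. The volume $\sigma$ tends to infinity in probability under the measures that define $\nu_\ve$, so we can use (B). If $\cc$ is bounded, it is determined by the configuration in a large ball. If $|\cc|>x$, this can also be seen in a large ball. It follows that
\begin{equation}\label{domin}
\nu\geq\P(|\cc|\in\cdot\ ,\ \cc\hbox{ is bounded})
\end{equation}
and that $\nu([x,\infty])\geq\P(|\cc|>x)$ for every $x$. Therefore
\begin{equation}\label{sandwich}
\P(|\cc|=\infty)\leq\theta(\Lambda)\leq\P(\cc\hbox{ is unbounded}).
\end{equation}
Let $0<\kappa<\br$. Replace each radius $r_i$ by $r_i-\kappa$, and discard the balls with $r_i\leq\kappa$. The new radius measure $\Lambda^\kappa$ has tail $f(\cdot+\kappa)$, and the associated function is $J(\cdot+\kappa)$. So $\theta(\Lambda^\kappa)\to\theta(\Lambda)$ as $\kappa\to0$. The new cluster contains the $\kappa$-neighborhood of $\cc$. By Lemma \ref{geom}\,(i), it has infinite volume a.s. on the event that $\cc$ is unbounded. Applying \eqref{sandwich} to $\Lambda^\kappa$, we get $\P(\cc\hbox{ is unbounded})\leq\theta(\Lambda^\kappa)$. This proves \eqref{formula}. In cases (ii) and (iii), \eqref{domin} then shows that $\nu$ is the law of $|\cc|$.

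It remains to study the tail of $\nu$. Set $y(\mu)=2M(0,\mu)+v_*$, which defines a homeomorphism of $[0,\infty)$. Let $m_1$ and $m_2$ be the images of $\dd\mu$ and $\dd\Phi$ under this map, so that
\begin{equation}\label{param}
\mu=m_1([0,y(\mu)]),\qquad\Phi(\mu)=m_2([0,y(\mu)]).
\end{equation}
With $x=v-v_*$, equations \eqref{keyeq} and \eqref{planeeq} become
$$\frac34\sqrt{\frac32}\int\frac{m_1(\dd y)}{(x+y)^{5/2}}=N_0''(v),\qquad\int\frac{m_2(\dd y)}{(x+y)^{1/2}}=w(v)^{-1/2}+P(v).$$

In the critical case, the right-hand sides are equivalent to positive multiples of $x^{-4/3}$ and $x^{-1/3}$. Karamata's Tauberian theorem for Stieltjes transforms \cite[Section 1.7]{BGT} shows that $m_1([0,y])$ and $m_2([0,y])$ are equivalent to positive multiples of $y^{7/6}$ and $y^{1/6}$ as $y\to0$. By \eqref{param}, $\mu^{-1/7}\Phi(\mu)$ has a positive finite limit as $\mu\to0$. The Tauberian theorem for Laplace transforms now gives (ii).

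In the subcritical case, the contributions of $\{y>1\}$ to both integrals are analytic near $x=0$. We integrate the first identity twice and use Lemma \ref{edge}\,(iii). This shows that Lemma \ref{abel} applies to the restrictions of $m_1$ and $m_2$ to $[0,1]$, and that the linear coefficient of $m_1([0,y])$ is not zero. By \eqref{param}, $\Phi$ extends analytically to a neighborhood of $\mu=0$. This gives (iii).
\end{proof}

\begin{corollary}\label{fixed}
Let $p$ and $j$ solve
$$p''=4p^2-2,\qquad j''=8\,p\,j,\qquad p(0)=p'(0)=j'(0)=0,\quad j(0)=1,$$
and let $t_c$ be the first positive zero of $j$. Consider balls of radius $r$ whose centers have intensity $\lambda\,\vol$. The root lies in an unbounded vacant component with probability $\sqrt{j(\lambda^{1/4}r)}$ if $\lambda r^4<t_c^4$, and with probability $0$ otherwise.
\end{corollary}

\begin{proof}
We have $p'^2=\frac83p^3-4p$, so $p$ oscillates periodically between $0$ and $-\sqrt{3/2}$. Since $p'$ solves the same linear equation as $j$, Sturm's separation theorem shows that $t_c$ is finite. For $\Lambda=\lambda\delta_r$, the solution of \eqref{system} is $u(x)=\sqrt\lambda\,p(\lambda^{1/4}(r-x))$ and $J(x)=j(\lambda^{1/4}(r-x))$.
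\end{proof}

\rem The function $\frac23p$ is a translate of the Weierstrass function with invariants $g_2=8/3$ and $g_3=0$. The zero $t_c$ is simple, so the percolation probability vanishes like the square root of the distance to the threshold. From the expansion $j(t)=1-\frac23t^4+\frac4{35}t^8-\cdots$, one finds numerically $t_c^4\approx2.11$. The expansion also provides a check. For small $\lambda$, one expects that the root fails to percolate because it lies in the hull of a single ball. The corollary gives the probability $\lambda r^4/3+O(\lambda^2)$, and $r^4/3$ is indeed the mean volume of $B^\bullet_r$ given by \cite{Hull}.

\section{Fractal percolation}\label{secfractal}

Let $\lambda>0$. Given $\pp$, let $\sum_i\delta_{(x_i,r_i)}$ be a Poisson point measure with intensity $\vol(\dd x)\otimes4\lambda\,r^{-5}\dd r$ on $\pp\times(0,\infty)$. The space and the point measure are jointly scale invariant. We study the closed set
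$$\kk=\{y\in\pp: D(y,x_i)\geq r_i\hbox{ for every $i$ such that }r_i<1\}.$$
For $0<\eta<1$, the {\it $\eta$-model} consists of the closed balls $B(x_i,r_i-\eta)$ with $\eta<r_i<1$. Its vacant set decreases to $\kk$ as $\eta\downarrow0$, and it contains the open $\eta$-neighborhood of $\kk$. We write $\theta_\eta$ for the probability that $\rho$ lies in an unbounded vacant component of the $\eta$-model. For $\lambda\leq49/512$, set
$$b=\frac12\Big(1-\sqrt{25-8\sqrt{9+8\lambda}}\Big)\in\Big(0,\frac12\Big].$$

\begin{theorem}\label{fractal}
{\rm (i)} If $\lambda\leq49/512$, then $\kk$ a.s. contains compact connected sets of arbitrarily large diameter. Moreover $\theta_\eta=\eta^{b/2+o(1)}$ as $\eta\to0$.

\noindent{\rm (ii)} If $\lambda>49/512$, then $\kk$ is a.s. totally disconnected. Moreover $\theta_\eta=0$ for all small enough $\eta$.
\end{theorem}

In this section, $(u,J)$ is the solution of \eqref{system} with $\br=1$ and $f(x)=\lambda(x^{-4}-1)$, $0<x\leq1$. The radius measure of the $\eta$-model has tail $f(\cdot+\eta)$. By Theorem \ref{main}, we have $\theta_\eta=\sqrt{J(\eta)}$ if $J>0$ on $[\eta,1]$, and the $\eta$-model is subcritical if $J$ vanishes in $(\eta,1)$.

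\begin{lemma}\label{euler}
If $\lambda\leq49/512$, then $J(x)\geq x^b$ on $(0,1]$, and $J(x)=x^{b+o(1)}$ as $x\to0$. If $\lambda>49/512$, then $J$ vanishes at some point of $(0,1)$.
\end{lemma}

\begin{proof}
Let $c=\frac14(3-\sqrt{9+8\lambda})$ be the negative root of $4c^2-6c-2\lambda=0$. Then $u_*(x)=c\,x^{-2}$ solves $u_*''=4u_*^2-2\lambda x^{-4}$. Note that $8c\geq-1/4$ if and only if $\lambda\leq49/512$.

Suppose that $\lambda\leq49/512$. Then $b(b-1)=8c$, so $\phi(x)=x^b$ solves $\phi''=8u_*\phi$. The function $g=u-u_*$ satisfies
$$g''=8u_*g+4g^2+2\lambda,\qquad g(1)=-c>0,\qquad g'(1)=2c<0.$$
By (S), $g>0$. Hence $J''\geq8u_*J$ as long as $J>0$. A second application of (S) shows that $J/\phi$ is nonincreasing, so that $J(x)\geq x^b$ on $(0,1]$.

Now let $\lambda$ be arbitrary, and assume that $J>0$ on $(0,1]$. Then $u\leq0$. The function $U(t)=e^{-2t}u(e^{-t})$, $t\geq0$, is nonpositive and solves
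$$U''+5U'=4U^2-6U-2\lambda(1-e^{-4t}).$$
The energy $\frac12U'^2+3U^2-\frac43U^3+2\lambda(1-e^{-4t})U$ has derivative $-5U'^2+8\lambda e^{-4t}U\leq-5U'^2$. So $U$ and $U'$ are bounded and $\int_0^\infty U'^2<\infty$. By the equation, $U''$ and $U'''$ are bounded too. It follows that $U'$ and $U''$ tend to $0$, and therefore $U(t)\to c$. In other words, $x^2J''(x)/J(x)\to8c$ as $x\to0$.

If $8c<-1/4$, comparison with an oscillating Euler equation shows that $J$ has zeros, which is a contradiction. If $8c\geq-1/4$, consider $\ell(t)=xJ'(x)/J(x)$, where $x=e^{-t}$. We have $\ell\leq b$ because $J/\phi$ is nonincreasing, and
$$\ell'=\ell^2-\ell-8U=(b-\ell)(1-b-\ell)+o(1)\geq(b-\ell)^2+o(1).$$
Hence $\ell(t)\to b$, which gives $J(x)=x^{b+o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fractal}]
The assertions about $\theta_\eta$ follow from Lemma \ref{euler}.

(i) We use the annuli $\aa_k$ of (C). Call an index $i$ {\it internal} to $\aa_k$ if $x_i\in\aa_k$ and $r_i<D(x_i,\partial\aa_k)$. For $0<\eta<1$, let $E_k(\eta)$ be the event that some path crosses $\aa_k$ from its inner boundary to its outer boundary and avoids the balls $B(x_i,r_i-2^k\eta)$, for all internal $i$ with $2^k\eta<r_i<2^k/\eta$. These balls are the same for $D$ and for the intrinsic metric of $\aa_k$. Given $\pp$, the Poisson points in different annuli are independent. By (C) and scaling, the events $E_k(\eta)$, $k\geq0$, are therefore independent and have the same probability.

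Consider the family of all balls $B(x_i,r_i-\eta)$ with $\eta<r_i<2^n/\eta$. Up to scaling, it is the $\eta^22^{-n}$-model. If the root lies in an unbounded vacant component for this family, then $E_0(\eta),\ldots,E_{n-1}(\eta)$ all occur. By Lemma \ref{euler},
$$\P(E_0(\eta))^n\geq\theta_{\eta^22^{-n}}\geq(\eta^22^{-n})^{b/2}.$$
Letting $n\to\infty$, we get $\P(E_0(\eta))\geq2^{-b/2}$ for every $\eta$. As $\eta\downarrow0$, the events $E_k(\eta)$ decrease to an event $E_k$ of probability at least $2^{-b/2}$. On $E_k$, a Hausdorff limit of crossing paths gives a compact connected set $\Gamma_k$, contained in the closure of $\aa_k$, which meets both boundaries and avoids the open balls of all internal indices.

Choose $\kappa>0$ such that $\P(E_0\cap\{T_1-T_0>4\kappa\})>0$. The events $E_k\cap\{T_{k+1}-T_k>4\kappa2^k\}$ are independent and have the same probability, so a.s. infinitely many of them occur. For such a $k$, the two boundaries of $\aa_k$ are at distance more than $4\kappa2^k$ from each other. Hence $\Gamma_k$ contains a point $y$ at distance at least $2\kappa2^k$ from both. The component of $y$ in $\Gamma_k\cap B(y,\kappa2^k)$ has diameter at least $\kappa2^k$. If $\kappa2^k>2$, every ball of radius less than $1$ that meets this component has an internal index. So the component is contained in $\kk$.

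(ii) By Lemma \ref{euler}, we can fix $\eta$ such that the $\eta$-model is subcritical. In what follows, $\cc(y)$ refers to this model. Suppose that, with positive probability, $\kk$ is not totally disconnected. Then there are $c,p_0>0$ and $L_0\geq1$ such that, with probability at least $p_0$, the set $\kk\cap B_{L_0}$ contains a connected set of diameter at least $cL_0$. Let $L\geq L_0$. We multiply distances by $L/L_0$ and discard the balls whose radius becomes at least $1$. This shows that, with probability at least $p_0$, the set $\kk\cap B_L$ contains a connected set of diameter at least $cL$.

The open $\eta$-neighborhood of this set is connected, is contained in $B_{2L}$, and is vacant in the $\eta$-model. By Lemma \ref{geom}\,(i), its volume exceeds $\sqrt L$ outside an event of vanishing probability. By scaling, we also have $\P(\vol(B_{4L})\leq L^5)\to1$. Consequently, with probability at least $p_0-o(1)$,
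$$\vol\{y\in B_{2L}:|\cc(y)|>\sqrt L,\ \vol(B(y,2L))\leq L^5\}>\sqrt L.$$
By Lemma \ref{geom}\,(ii), the mean of the left-hand side is at most $L^5\,\P(|\cc|>\sqrt L)$. This tends to $0$ by Theorem \ref{main}\,(iii), which is a contradiction.
\end{proof}

\rem Theorem \ref{fractal} suggests that, for $\lambda\leq49/512$, the nontrivial components of $\kk$ have dimension $4-b/2$, which equals $15/4$ at the threshold. The proof of Lemma \ref{gasket} also suggests that they are related to the scaling limits of planar maps with large faces \cite{LGM}. We do not prove either statement here.

\begin{thebibliography}{99}\small

\bibitem{Ang} O. Angel, Growth and percolation on the uniform infinite planar triangulation. {\it Geom. Funct. Anal.} 13 (2003), 935--974.

\bibitem{BCM} O. Bernardi, N. Curien, G. Miermont, A Boltzmann approach to percolation on random triangulations. {\it Canad. J. Math.} 71 (2019), 1--43.

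\bibitem{BGT} N.H. Bingham, C.M. Goldie, J.L. Teugels, {\it Regular Variation}. Cambridge University Press, 1987.

\bibitem{BBG} G. Borot, J. Bouttier, E. Guitter, A recursive approach to the $O(n)$ model on random maps via nested loops. {\it J. Phys. A} 45 (2012), 045002.

\bibitem{BDG1} J. Bouttier, P. Di Francesco, E. Guitter, Geodesic distance in planar graphs. {\it Nuclear Phys. B} 663 (2003), 535--567.

\bibitem{BDG2} J. Bouttier, P. Di Francesco, E. Guitter, Planar maps as labeled mobiles. {\it Electron. J. Combin.} 11 (2004), R69.

\bibitem{BG} J. Bouttier, E. Guitter, The three-point function of planar quadrangulations. {\it J. Stat. Mech.} (2008), P07020.

\bibitem{BC} E.I. Broman, F. Camia, Universal behavior of connectivity properties in fractal percolation models. {\it Electron. J. Probab.} 15 (2010), 1394--1414.

\bibitem{CS} P. Chassaing, G. Schaeffer, Random planar lattices and integrated superBrownian excursion. {\it Probab. Theory Related Fields} 128 (2004), 161--212.

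\bibitem{CCD} J.T. Chayes, L. Chayes, R. Durrett, Connectivity properties of Mandelbrot's percolation process. {\it Probab. Theory Related Fields} 77 (1988), 307--324.

\bibitem{Plane} N. Curien, J.-F. Le Gall, The Brownian plane. {\it J. Theoret. Probab.} 27 (2014), 1249--1291.

\bibitem{Hull} N. Curien, J.-F. Le Gall, The hull process of the Brownian plane. {\it Probab. Theory Related Fields} 166 (2016), 187--231.

\bibitem{GMS} M. Gorny, \'E. Maurel-Segala, A. Singh, The geometry of a critical percolation cluster on the UIPT. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018), 2203--2238.

\bibitem{Uniq} J.-F. Le Gall, Uniqueness and universality of the Brownian map. {\it Ann. Probab.} 41 (2013), 2880--2960.

\bibitem{Disks} J.-F. Le Gall, Brownian disks and the Brownian snake. {\it Ann. Inst. H. Poincar\'e Probab. Statist.} 55 (2019), 237--313.

\bibitem{Haus} J.-F. Le Gall, The volume measure of the Brownian sphere is a Hausdorff measure. {\it Electron. J. Probab.} 27 (2022), arXiv:2105.05615.

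\bibitem{LGM} J.-F. Le Gall, G. Miermont, Scaling limits of random planar maps with large faces. {\it Ann. Probab.} 39 (2011), 1--69.

\bibitem{LGR} J.-F. Le Gall, A. Riera, Some explicit distributions for Brownian motion indexed by the Brownian tree. {\it Markov Process. Related Fields} 26 (2020), 659--686.

\bibitem{MR} R. Meester, R. Roy, {\it Continuum Percolation}. Cambridge University Press, 1996.

\bibitem{Men} L. M\'enard, Percolation probability and critical exponents for site percolation on the UIPT. {\it Canad. J. Math.} 75 (2023), 1869--1903.

\bibitem{MM} S. Mertens, C. Moore, Continuum percolation thresholds in two dimensions. {\it Phys. Rev. E} 86 (2012), 061109.

\bibitem{Mie} G. Miermont, The Brownian map is the scaling limit of uniform random plane quadrangulations. {\it Acta Math.} 210 (2013), 319--401.

\bibitem{Rie} A. Riera, Isoperimetric inequalities in the Brownian plane. {\it Ann. Probab.} 50 (2022), 2013--2055.

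\bibitem{SW} S. Sheffield, W. Werner, Conformal loop ensembles: the Markovian characterization and the loop-soup construction. {\it Ann. of Math.} 176 (2012), 1827--1917.

\end{thebibliography}

\end{document}
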